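\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title{Optimal Distributed Optimization over Networks in Every Norm:\\ the Communication Rate is the UMD Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many communication rounds a network of diameter $D$ needs to minimize a sum $\sum_{i=1}^m f_i$ of Lipschitz convex functions, when regularity is measured in an arbitrary norm. In high dimension, the answer is the norm's constant $\beta$ of unconditionality of martingale differences (UMD). The optimal normalized error after $T$ rounds is asymptotically between $\beta D/(2T)$ and $\beta D/T$, and on tree networks it is asymptotic to $\beta D/(2T)$. Thus, the Euclidean rate $1/T$ extends to the $\ell_r$-sums of a Banach space if and only if the space is UMD. In $\ell_p^n$ with $n$ large, the number of rounds is $\Theta(D\min\{p^*,\log n\}/\varepsilon)$ for every $p\in[1,\infty]$, where $p^*=\max\{p,p/(p-1)\}$. The upper bounds come from a new deterministic dual splitting method that sends two vectors per link and round. The lower bounds hold for all randomized protocols, even with superpolynomially long messages. The method also gives the accelerated Euclidean rates, multiplied by $\beta$, for strongly convex functions, smooth functions, and functions with both properties.
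\end{abstract}

\section{Introduction}

We consider the problem
\begin{equation}\label{eq:main}
\min_{x\in Q}\;F(x),\qquad F(x)=\sum_{i=1}^m f_i(x),
\end{equation}
where $Q$ is a closed convex subset of a normed space $X=(\R^n,\|\cdot\|)$. The convex function $f_i$ is known only to node $i$ of a fixed connected graph, and nodes exchange messages with their neighbors in synchronous rounds.

Uribe, Lee, Gasnikov and Nedi\'c~\cite{ULGN} asked whether distributed methods can match centralized ones, and gave near-optimal dual algorithms for four classes of functions in the Euclidean norm. For $M$-Lipschitz functions on a ball of radius $R$, the number of rounds is proportional to $MR/\varepsilon$, although $(MR/\varepsilon)^2$ subgradients are needed. Many applications, including the barycenter problems in~\cite{ULGN}, are naturally posed in other norms. The extension to $p$-norms outlined in~\cite{ULGN} compares the norm with the quadratic form of the graph Laplacian, which costs a power of the dimension. Three lines of work bear on whether this cost is necessary.

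\begin{itemize}
\item The Euclidean theory is well developed. The rate $1/\varepsilon$ is attained in~\cite{LLZ,S18,ULGN}, and matching black-box lower bounds appear in~\cite{AS,S18}. See~\cite{S17} for the smooth and strongly convex case and~\cite{YK,DN} for recent refinements. Non-Euclidean variants such as~\cite{LLZ,Rog} use a Bregman distance for the primal variable, but the consensus multipliers still introduce dimension factors.

\item Centralized complexity in other norms is governed by uniform convexity. In high-dimensional $\ell_p$, it takes about $(MR/\varepsilon)^{\max\{2,p\}}$ subgradients~\cite{NY}. See~\cite{GN} for smooth functions, \cite{BGMM} for non-dual pairs of norms, and~\cite{SST} for the role of martingale type in online learning. Running these methods along a spanning tree transfers their exponents to the number of rounds.

\item Sherman's area convexity~\cite{Sh} gives $\tilde O(1/\varepsilon)$ iterations for bilinear games between a box and a simplex. It has been applied to barycenters~\cite{DT} and extended to matrices~\cite{JT}. This is the closest precedent for our upper bound when $p\in\{1,\infty\}$. It does not identify the norms in which such a rate is possible.
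\end{itemize}

In this paper, we determine the round complexity for every norm; see Theorems~\ref{thm:main} and~\ref{thm:lp} and Table~\ref{tab:one}. The governing quantity is the UMD constant, which measures how much a martingale can grow when the signs of its increments are changed. On trees, the upper and lower bounds agree asymptotically, including the leading constant. For $\ell_p$, this constant is Burkholder's $p^*-1$. To our knowledge, neither the connection with UMD spaces nor the tight bounds for $p\ne2$ were known.

\begin{table}[h]
\centering
\caption{Communication rounds for Lipschitz functions in $\ell_p^n$ with $n$ large, where $\rho=MR/\varepsilon$. The first two rows omit logarithmic factors, and the second omits the network factor.}\label{tab:one}
\begin{tabular}{lll}\toprule
Approach & Reference & Rounds\\\midrule
Mirror descent along a tree, fixed $p<\infty$ & \cite{NY} & $D\rho^{\max\{2,p\}}$\\
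Euclidean methods and norm comparison & \cite{LLZ,S18,ULGN} & $n^{|1/2-1/p|}\rho$\\
Black-box lower bound, $p=2$ & \cite{AS,S18} & $\Omega(D\rho)$\\
Upper and lower bound, $1\le p\le\infty$ & \textbf{This paper} & $\Theta(D\min\{p^*,\log n\}\rho)$\\\bottomrule
\end{tabular}
\end{table}

Several ingredients are borrowed. We build potential functions by Burkholder's method~\cite{Bu}, which entered online learning in~\cite{FRS}. Kalton, Konyagin and Vesel\'y~\cite{KKV} related the UMD property to writing the duality pairing as a difference of convex functions. Our closed-form potential is a variant of the Bellman function of Nazarov and Treil~\cite{NT}. The lower bound uses the standard pointer-chasing argument; see~\cite{NW}. The new steps are the splitting method that turns such potentials into an algorithm, and the construction that turns any martingale into a hard optimization problem.

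Section~\ref{sec:pre} recalls UMD constants, and Section~\ref{sec:prob} states the model and the main results. Section~\ref{sec:pd} introduces the algorithm. Section~\ref{sec:up} derives its complexity for four function classes. Section~\ref{sec:low} proves the lower bound and completes the main theorems. Sections~\ref{sec:disc} and~\ref{sec:conc} discuss the results and the remaining questions.

\medskip\noindent\textbf{Notation:} We write $X^*$ for the dual space, $\|\cdot\|_*$ for its norm, and $f^*$ for the Fenchel conjugate. For $z=(x,y)\in X\times X^*$, let $\pi(z)=\ip{x}{y}$. The conjugate exponent of $p$ is $p'$, and $p^*=\max\{p,p'\}$. The space $\ell_r^N(X)$ is $X^N$ with norm $(\frac1N\sum_l\|x_l\|^r)^{1/r}$. Its dual is $\ell_{r'}^N(X^*)$ under the averaged pairing. All spaces are real and nonzero, and all martingales take finitely many values.

\section{Preliminaries}\label{sec:pre}

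\begin{definition}
For a Banach space $E$ and $1<r<\infty$, let $\beta_{r,k}(E)$ be the smallest constant such that
\[
\Big\|\sum_{t=1}^k\epsilon_t(x_t-x_{t-1})\Big\|_{L_r}\le\beta_{r,k}(E)\,\|x_k\|_{L_r}
\]
for all $E$-valued martingales $x_0,\dots,x_k$ and all signs $\epsilon_t$. The \emph{UMD constant} is $\beta_r(E)=\sup_k\beta_{r,k}(E)$, and $E$ is \emph{UMD} if it is finite.
\end{definition}

The sequence $\beta_{r,k}$ is nondecreasing in $k$ and satisfies $1\le\beta_{r,k}\le2k$. By Fubini's theorem, $\beta_{r,k}(\ell_r^N(X))=\beta_{r,k}(X)$. Also, $\beta_{r,k}(E)$ is the supremum of $\beta_{r,k}(X)$ over the finite-dimensional subspaces $X$ of $E$.

For a martingale $z_t=(x_t,y_t)$ in $X\times X^*$, put $c_t=\E\pi(z_t)$. We call $\sum_{t=1}^k|c_t-c_{t-1}|$ its \emph{variation}. Since $c_t-c_{t-1}=\E\ip{x_t-x_{t-1}}{y_k}$, the duality between $L_r$ and $L_{r'}$ gives
\begin{equation}\label{eq:var}
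\beta_{r,k}(X)=\sup\Big\{\sum_{t=1}^k|c_t-c_{t-1}|\;:\;\|x_k\|_{L_r}\le1,\ \|y_k\|_{L_{r'}}\le1\Big\}.
\end{equation}

The following known facts are used only to evaluate our bounds in specific spaces.

\begin{theorem}\label{thm:known}
Let $1<p<\infty$. Then:
\begin{enumerate}
\item[(i)] $\beta_p(\R)=p^*-1$ \cite{Bu};
\item[(ii)] $\beta_2(E)\le C\beta_p(E)$ for every Banach space $E$ \cite[Theorem 4.2.3]{HNVW};
\item[(iii)] $\beta_p(S_p)\le Cp^*$ for the Schatten class $S_p$ \cite{Ra}.
\end{enumerate}
Here $C$ is an absolute constant.
\end{theorem}

If $n\ge8$ and $p^*>\ln n$, moving $p$ toward $2$ until $p^*=\ln n$ distorts the norms of $\ell_p^n$ and $S_p^n$ by a factor of at most $e$. Hence, for all $p\in[1,\infty]$,
\begin{equation}\label{eq:Lam}
\beta_2(\ell_p^n),\ \beta_2(S_p^n)=O(\Lambda),\qquad\Lambda=\min\{p^*,\ln n\}.
\end{equation}

\section{Problem Statement}\label{sec:prob}

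Fix a connected undirected graph $\mathcal G$ with $m\ge2$ nodes and diameter $D$. The graph, the set $Q$ and the constants below are known to all nodes.

\begin{assumption}\label{as}
Each $f_i:X\to\R$ is convex, $0\in Q$, and one of the following holds with respect to $\|\cdot\|$:
\begin{enumerate}
\item[(a)] each $f_i$ is $M_i$-Lipschitz, and $Q$ lies in the ball of radius $R$ about $0$;
\item[(b)] each $f_i$ is $M_i$-Lipschitz, and $F$ is $\mu$-strongly convex on $Q$;
\item[(c)] each $f_i$ is $L_i$-smooth, and $Q$ lies in the ball of radius $R$ about $0$;
\item[(d)] each $f_i$ is $L_i$-smooth, and $F$ is $\mu$-strongly convex on $Q$.
\end{enumerate}
We write $M=\sum_iM_i$, $L=\sum_iL_i$ and $F^\star=\min_QF$.
\end{assumption}

We use the communication model of Tsitsiklis and Luo~\cite{TL}, placed on a graph. In each round of a \emph{$B$-bit protocol}, every node sends $B$ bits to each neighbor. These bits may depend in any way on its function, the messages it has received, and shared random coins. After $T$ rounds, node $1$ outputs $\hat x\in Q$. Some bound on $B$ is necessary, since otherwise the nodes could transmit their functions.

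Under Assumption~\ref{as}(a), with $Q$ the unit ball, define the minimax error
\[
\Err_T(X,B)=\sup_{M_i\ge0,\ \sum_iM_i=1}\ \ \inf_{\text{protocols}}\ \ \sup_{f_1,\dots,f_m}\ \E\,[F(\hat x)-F^\star].
\]
For general $M$ and $R$, this quantity is multiplied by $MR$.

In a fixed dimension, cutting-plane methods eventually converge linearly, so polynomial rates describe the high-dimensional regime. For a Banach space $E$ and $1<r<\infty$, we therefore set
\[
\Err^\infty_T(E,r)=\sup_{X\subseteq E,\ \dim X<\infty}\ \limsup_{N\to\infty}\ \Err_T\big(\ell_r^N(X),N^2\big).
\]
For example, $E=\R$ and $r=p$ gives the spaces $\ell_p^N$. The proofs allow $N^2$ to be replaced by any larger polynomial.

\begin{theorem}\label{thm:main}
Let $E$ be a Banach space, $1<r<\infty$ and $j=\lceil T/D\rceil$. Write $\Err^\infty_T=\Err^\infty_T(E,r)$.
\begin{enumerate}
\item[(i)] For every $T\ge1$,
\[
\frac{\beta_{r,j}(E)}{14\,j}\le\Err^\infty_T\le\frac{4\,\beta_{r,j}(E)}{j}.
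\]
\item[(ii)] We have
\[
\tfrac12\beta_r(E)D\le\liminf_{T\to\infty}T\Err^\infty_T\le\limsup_{T\to\infty}T\Err^\infty_T\le\beta_r(E)D.
\]
If $\mathcal G$ is a tree, then $\lim_{T\to\infty}T\Err^\infty_T=\frac12\beta_r(E)D$.
\end{enumerate}
In particular, $\Err^\infty_T=O(1/T)$ if and only if $E$ is UMD.
\end{theorem}

\begin{theorem}\label{thm:lp}
There is an absolute constant $C$ with the following property. Let $p\in[1,\infty]$, $j=\lceil T/D\rceil$, $B\ge Cn\log(mT)$ and $n\ge Cj^6\log^2(mTB)$. Then, up to absolute constant factors,
\[
\Err_T(\ell_p^n,B)\asymp\min\Big\{1,\ \frac{\min\{p^*,\ln n\}}{j}\Big\}.
\]
The same holds for $n\times n$ matrices with the Schatten $p$-norm if $B\ge Cn^2\log(mT)$.
\end{theorem}

\section{Primal-Dual Analysis on a Spanning Tree}\label{sec:pd}

In this section, we describe the algorithm in terms of a sequence of potential functions and prove one inequality from which all upper bounds follow. We then construct the potentials.

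Fix an even $T\ge2$. For $t=0,\dots,T$, let $\sigma_t=(-1)^t$. Let $\alpha_0=\alpha_T=1/2$, and let $\alpha_t=1$ otherwise.

\begin{definition}
A \emph{kernel} is a sequence $\psi_{-1},\psi_0,\dots,\psi_T$ of finite, nonnegative convex functions on $X\times X^*$ that grow superlinearly and satisfy
\begin{equation}\label{eq:ker}
\psi_{t-1}\le\psi_t+\alpha_t\sigma_t\pi,\qquad t=0,\dots,T.
\end{equation}
\end{definition}

\subsection{The Splitting Method}

Take a spanning tree with root $o$. Let $d_i$ be the depth of node $i$, and let $V_e$ be the set of nodes below edge $e$. Given scales $R>0$ and $M_e>0$, put
\[
\psi_{e,t}(x,y)=M_eR\,\psi_t(x/R,\,y/M_e).
\]
These functions also satisfy~\eqref{eq:ker}. Within the algorithm, $f_o$ includes the indicator function of $Q$.

\begin{algorithm}[h]
\caption{Distributed dual splitting with a kernel}\label{alg}
\begin{algorithmic}[1]
\STATE Every tree edge $e$ holds $\xi_e=0\in X^*\times X$.
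\FOR{$t=0,1,\dots,T$, at each node $i$ with $d_i\equiv t\pmod 2$,}
\STATE Choose $u\in X$ and $a_e\in X^*$, for $e\ni i$, to minimize
\[
\alpha_t\Big[f_i(u)+f_i^*\Big(\sum_{e\ni i}a_e\Big)\Big]+\sum_{e\ni i}\psi_{e,t}^*\big(\xi_e-\alpha_t(a_e,\sigma_tu)\big).
\]
\STATE Set $u_{i,t}=u$ and $\xi_e\leftarrow\xi_e-\alpha_t(a_e,\sigma_tu)$ for $e\ni i$.
\STATE If $t<T$, send each $\xi_e$ across $e$.
\ENDFOR
\STATE The root outputs $\hat x=\frac2T\sum_{t\text{ even}}\alpha_tu_{o,t}$.
\end{algorithmic}
\end{algorithm}

The algorithm uses $T$ rounds. Line 3 is a convex problem involving only local data.

\begin{lemma}\label{lem:energy}
The minimum in Line 3 is attained and is at most $\sum_{e\ni i}\psi_{e,t-1}^*(\xi_e)$.
\end{lemma}

\begin{proof}
For $z=(x_e,y_e)_{e\ni i}$, define $\varphi(z)=f_i(x)+f_i^*(\sigma_t\sum_ey_e)$ if all $x_e$ equal a common $x$, and $\varphi(z)=+\infty$ otherwise. Its conjugate at $(a_e,b_e)_e$ is $f_i^*(\sum_ea_e)+f_i(u)$ if all $b_e$ equal a common $\sigma_tu$, and is $+\infty$ otherwise. Let
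\[
\Psi(z)=\sum_e\big[\psi_{e,t}(z_e)-\ip{\xi_e}{z_e}\big].
\]
The Fenchel--Young inequality gives $\varphi(z)\ge\sigma_t\sum_e\pi(z_e)$. Hence, by~\eqref{eq:ker},
\[
\alpha_t\varphi(z)+\Psi(z)\ge\sum_e\big[\psi_{e,t-1}(z_e)-\ip{\xi_e}{z_e}\big]\ge-\sum_e\psi_{e,t-1}^*(\xi_e)>-\infty.
\]
The function $\varphi$ is proper and convex, and $\Psi$ is finite and convex. By Fenchel's duality theorem, the minimum in Line 3 is attained and equals $-\inf(\alpha_t\varphi+\Psi)$.
\end{proof}

\begin{theorem}\label{thm:master}
The output of Algorithm~\ref{alg} lies in $Q$. For $i\ne o$, let $g_i\in\partial f_i(\hat x)$, and put $G_e=\sum_{i\in V_e}g_i$. There are signs $s_e$ such that, for every $x\in Q$,
\begin{equation}\label{eq:master}
F(\hat x)-F(x)\le\frac2T\sum_e\psi_{e,T}(x,s_eG_e).
\end{equation}
\end{theorem}

\begin{proof}
Each node acts with total weight $T/2$. Let $\bar u_i$ be the weighted average of its points $u_{i,t}$. Then $\hat x=\bar u_o\in Q$. Let $a_{e,t}$ be the vector chosen on edge $e$ at step $t$, and let $a_{i,t}=\sum_{e\ni i}a_{e,t}$.

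At each step, exactly one endpoint of each edge acts. Therefore, Lemma~\ref{lem:energy} telescopes:
\begin{equation}\label{eq:tele}
\sum_t\sum_{i\text{ acting}}\alpha_t\big[f_i(u_{i,t})+f_i^*(a_{i,t})\big]+\sum_e\psi_{e,T}^*(\xi_{e,T})\le\sum_e\psi_{e,-1}^*(0)\le0.
\end{equation}
If $e^0$ and $e^1$ are the endpoints of $e$ of even and odd depth, the final state of $e$ is
\begin{equation}\label{eq:state}
\xi_{e,T}=-\Big(\sum_t\alpha_ta_{e,t},\ \frac T2(\bar u_{e^0}-\bar u_{e^1})\Big).
\end{equation}
For any $y_e\in X^*$, substitute in~\eqref{eq:tele} the bounds
\[
f_i^*(a)\ge\ip{x}{a}-f_i(x),\qquad\psi_{e,T}^*(\xi)\ge\ip{\xi}{(x,y_e)}-\psi_{e,T}(x,y_e).
\]
All terms containing $a_{e,t}$ cancel. Jensen's inequality then gives
\[
\sum_i[f_i(\bar u_i)-f_i(x)]-\sum_e\ip{\bar u_{e^0}-\bar u_{e^1}}{y_e}\le\frac2T\sum_e\psi_{e,T}(x,y_e).
\]
Take $y_e=s_eG_e$, where $s_e=1$ if the lower endpoint of $e$ is $e^0$, and $s_e=-1$ otherwise. Summing along the paths to the root shows that the second sum equals $\sum_{i\ne o}\ip{\bar u_i-\hat x}{g_i}$. Finally, $f_i(\bar u_i)-\ip{\bar u_i-\hat x}{g_i}\ge f_i(\hat x)$.
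\end{proof}

\subsection{A Kernel for Every Norm}

Let $\omega(x,y)=\|x\|^r/r+\|y\|_*^{r'}/r'$.

\begin{lemma}\label{lem:kernel}
For every $\eta>0$, there is a kernel with $\psi_T=(\frac12\beta_{r,T}(X)+\eta)\,\omega$ and
\[
\eta\,\omega\le\psi_t\le\psi_T+\tfrac12\omega\qquad\text{for all }t.
\]
\end{lemma}

\begin{proof}
For $t<T$, define
\[
\psi_t(z)=\inf\ \E\Big[\psi_T(z_T)+\sum_{s=t+1}^T\alpha_s\sigma_s\pi(z_s)\Big],
\]
where the infimum is over martingales $z_{t+1},\dots,z_T$ with $\E z_{t+1}=z$. Mixing two such martingales with a coin revealed at time $t+1$ shows that $\psi_t$ is convex. Prepending the constant $z_t=z$ proves~\eqref{eq:ker}. The constant martingale gives the upper bound, since $|\sum_{s>t}\alpha_s\sigma_s|\le1/2$ and $|\pi|\le\omega$.

For the lower bound, let $c_s=\E\pi(z_s)$. When $t=-1$,
\[
\sum_{s=0}^T\alpha_s\sigma_sc_s=\frac12\sum_{s=1}^T\sigma_s(c_s-c_{s-1}).
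\]
When $t\ge0$, multiply the whole martingale by an independent random sign, which does not change the cost, and prepend $z_t=0$. Then $c_t=0$, and the same identity holds with both sums starting at $s=t+1$.

In either case, there are at most $T$ increments. By~\eqref{eq:var} and Young's inequality, the sum is at least $-\frac12\beta_{r,T}(X)\,\E\omega(z_T)$. Thus, the cost is at least $\eta\,\E\omega(z_T)\ge\eta\,\omega(z)$.
\end{proof}

\subsection{A Separable Kernel for $\ell_p$}

Suppose that $H\pm\pi/2$ are both finite, convex, nonnegative and superlinear. Then
\begin{equation}\label{eq:stat}
\psi_{-1}=\psi_T=H,\qquad\psi_t=H-\sigma_t\pi/2\quad(0\le t<T)
\end{equation}
is a kernel, with equality in~\eqref{eq:ker}. For $\ell_p$, such a function can be written down.

\begin{lemma}\label{lem:explicit}
Let $2\le p<\infty$. On the convex set $\{(x,y,v)\in\R^3:v>0,\ v\ge|y|,\ v\ge|x|^{p-1}\}$, define
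\[
h(x,y,v)=x^2v^{2-p'}+y^2v^{p'-2}+9(p-1)v^{p'}.
\]
Then $H(x,y)=\frac12\sum_{l=1}^n\inf_vh(x_l,y_l,v)$ defines a kernel for $\ell_p^n$ through~\eqref{eq:stat}. Moreover, $H\le9p$ when $\|x\|_p\le1$ and $\|y\|_{p'}\le1$. For $1<p<2$, exchanging $x$ with $y$ and $p$ with $p'$ gives the same conclusion with $9p'$.
\end{lemma}

\begin{proof}
Put $a=2-p'\in[0,1)$, $s=x/v^{1-a}$ and $t=y/v$, so that $|s|,|t|\le1$. In the direction $(v^{-a/2}\delta_1,\,v^{a/2}\delta_2,\,v^{a/2}\delta_3)$, the second derivative of $h$ is
\[
2\delta_1^2+2\delta_2^2+4as\,\delta_1\delta_3-4at\,\delta_2\delta_3+\big[9p'-a(1-a)s^2+a(1+a)t^2\big]\delta_3^2.
\]
The bracket is at least $8$, and $4|\delta_i\delta_3|\le\delta_i^2+4\delta_3^2$. Hence, the expression is at least $\delta_1^2+\delta_2^2\ge2|\delta_1\delta_2|$. The second derivative of $xy$ in the same direction is $2\delta_1\delta_2$. Therefore, $h\pm xy$ are convex, and minimization over $v$ preserves convexity.

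Let $b=\max\{|x|^p,|y|^{p'}\}$, so that $|xy|\le b$. We have $h\ge9v^{p'}\ge9b$. The smallest feasible $v$ gives $\inf_vh\le9pb$, and this also holds when $b=0$. These bounds give the remaining claims.
\end{proof}

\begin{remark}
In the Euclidean case, take $H=(\|x\|^2+\|y\|^2)/4$, a limiting choice without superlinear growth. For two nodes and $0<t<T$, Line 3 becomes a proximal step followed by a reflection. Thus, Algorithm~\ref{alg} extends Peaceman--Rachford splitting~\cite{LM} to general norms.
\end{remark}

\section{Algorithms and Iteration Complexity Analysis}\label{sec:up}

We now apply Theorem~\ref{thm:master} to each class in Assumption~\ref{as}.

\subsection{Sums of Lipschitz Functions}

With $M_e\ge\sum_{i\in V_e}M_i$, both arguments of $\psi_T$ in~\eqref{eq:master} lie in the unit balls. Note also that $\sum_e\sum_{i\in V_e}M_i=\sum_iM_id_i$. For example, on a breadth-first tree, the kernel of Lemma~\ref{lem:explicit} gives
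\[
F(\hat x)-F^\star\le\frac{18\,p^*DMR}{T}\qquad\text{in }\ell_p^n,\quad1<p<\infty.
\]
The next theorem gives the sharp constant and accounts for finite precision.

\begin{theorem}\label{thm:lip}
Let Assumption~\ref{as}(a) hold, let $T\ge2$ be even, and let $\eta\in(0,1]$. There is a deterministic $T$-round protocol on the tree, with messages of $O_r(n\log(mT/\eta))$ bits, whose output at the root satisfies
\[
F(\hat x)-F^\star\le\frac{\beta_{r,T}(X)\,R\sum_iM_id_i}{T}+\eta MR.
\]
\end{theorem}

\begin{proof}
Normalize $M=R=1$. Use Lemma~\ref{lem:kernel} with parameter $\eta_0$, and let $M_e=\eta_0+\sum_{i\in V_e}M_i$. With exact messages, \eqref{eq:master} bounds the error by
\[
\frac{\beta_{r,T}(X)+2\eta_0}{T}\sum_eM_e.
\]
Since $\beta_{r,T}\le2T$, taking $\eta_0=\eta/(20m)$ gives the claim with $\eta/2$ in place of $\eta$.

It remains to round the messages. Give $X^*\times X$ the maximum of the two norms, and write $P$ for quantities of size $(mT/\eta)^{O_r(1)}$. Put $s=\min\{r,r'\}>1$. By Lemma~\ref{lem:kernel}, each $\psi_{e,t}^*$ is nonnegative, is at most $P$ on the unit ball, and satisfies $\psi_{e,t}^*(\xi)\ge\|\xi\|^s/P-1$.

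Fix a maximal $\theta$-separated subset of $X^*\times X$, where $\theta\le1$. In place of $\xi$, transmit a point $\xi'$ of this subset within distance $\theta$ of $(1-\theta)\xi$. Then $\xi'=(1-\theta)\xi+\theta\zeta$ with $\|\zeta\|\le1$, so
\[
\psi_{e,t}^*(\xi')\le\psi_{e,t}^*(\xi)+\theta P,\qquad\|\xi'-\xi\|\le\theta(1+\|\xi\|).
\]

Let $\Xi$ be the largest norm of any state during the run, before or after rounding. Line 4 gives $\alpha_t\|u_{i,t}\|\le2\Xi$. Also, $f_i(u)+f_i^*(a)\ge f_i(u)-f_i(0)\ge-\|u\|$. Summing Lemma~\ref{lem:energy} up to the step at which $\Xi$ is attained yields $\Xi^s/P-1\le P(1+\Xi)$. Thus, $\Xi\le P$, with a bound independent of $\theta$.

Consequently, rounding changes~\eqref{eq:tele} and~\eqref{eq:state} by at most $\theta P$, and adds at most $\theta P$ to the error. Choose $\theta=1/P$ so that this is at most $\eta/2$. By a volume comparison, only $P^{2n}$ different messages can occur.
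\end{proof}

Theorem~\ref{thm:lip} shows that $O(\beta_r(X)DMR/\varepsilon)$ rounds suffice in any norm.

\subsection{Sums of Strongly Convex or Smooth Functions}

In this subsection, messages are real vectors, the constants $M_i$ and $L_i$ are positive, and $\beta=\beta_2(X)$.

\begin{theorem}\label{thm:four}
Restarting Algorithm~\ref{alg} on a breadth-first tree finds $\hat x\in Q$ with $F(\hat x)-F^\star\le\varepsilon$, using $O(1)$ vectors per link and round, in
\[
O\Big(\frac{\beta DM}{\sqrt{\mu\varepsilon}}\Big),\qquad O\Big(\beta D\sqrt{\frac{LR^2}{\varepsilon}}\Big),\qquad O\Big(\beta D\sqrt{\frac L\mu}\,\log\frac{\Delta_0}{\varepsilon}\Big)
\]
rounds under Assumption~\ref{as}(b), (c) and (d), respectively. Here $\varepsilon\le M^2/\mu$ in (b), $\varepsilon\le LR^2$ in (c), and $\Delta_0\ge\max\{2\varepsilon,F(0)-F^\star\}$ is a known bound in (d).
\end{theorem}

\begin{proof}
Let $x^\star$ be a minimizer. A stage starts from $x^0\in Q$ with a known bound $F(x^0)-F^\star\le\Delta$. Then $\|x^0-x^\star\|\le\rho$, where $\rho=2R$ in (c) and $\rho=\sqrt{2\Delta/\mu}$ in (b) and (d). We show how to halve $\Delta$.

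Translate $x^0$ to the origin and use Lemma~\ref{lem:kernel} with $r=2$ and $\eta=1/2$. The scales enter only through their ratios $\lambda_e>0$, which we may choose. Writing $\Delta^+=F(\hat x)-F^\star$, inequality~\eqref{eq:master} gives
\begin{equation}\label{eq:quad}
\Delta^+\le\frac\beta T\sum_e\Big(\lambda_e\rho^2+\frac{\|G_e\|_*^2}{\lambda_e}\Big).
\end{equation}

In case (b), take $\lambda_e=\sum_{i\in V_e}M_i/\rho$. Then $\Delta^+\le2\beta DM\rho/T$, so $T\ge4\beta DM\rho/\Delta$ halves the bound.

In cases (c) and (d), subtract $\ip{\cdot}{\nabla f_i(x^0)}$ from each non-root function and add all these linear terms to the root. This leaves $F$ unchanged and makes $g_i=\nabla f_i(\hat x)-\nabla f_i(x^0)$. In any norm, convexity and smoothness give
\[
\|\nabla f_i(x)-\nabla f_i(x^\star)\|_*^2\le2L_i\big[f_i(x)-f_i(x^\star)-\ip{x-x^\star}{\nabla f_i(x^\star)}\big].
\]
For $x\in Q$, the brackets sum to at most $F(x)-F^\star$. Hence, $\sum_{i\ne o}\|g_i\|_*^2/L_i\le4(\Delta^++\Delta)$.

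Let $L_e=\sum_{i\in V_e}L_i$. Each node belongs to at most $D$ of the sets $V_e$. Together with the Cauchy--Schwarz inequality, this gives
\[
\sum_eL_e\le DL,\qquad\sum_e\|G_e\|_*^2/L_e\le4D(\Delta^++\Delta).
\]
Taking $\lambda_e=20\beta DL_e/T$ in~\eqref{eq:quad} and rearranging, we obtain
\[
\Delta^+\le25\Big(\frac{\beta D}{T}\Big)^2L\rho^2+\frac\Delta4.
\]
Thus, $T\ge10\beta D\rho\sqrt{L/\Delta}$ halves the bound.

In case (b), start from $x^0=0$ and $\Delta=2M^2/\mu$. In case (c), start from a minimizer of $\ip{\cdot}{\nabla F(0)}$ over $Q$, for which $\Delta=LR^2$ is valid. In case (d), start from $x^0=0$ and $\Delta=\Delta_0$. Broadcasting $x^0$ and summing the gradients takes $O(D)$ rounds per stage, which is dominated by $T$. The stage lengths grow geometrically in (b) and (c) and are constant in (d).
\end{proof}

Theorem~\ref{thm:four} needs strong convexity of the sum only. No individual $f_i$ has to be strongly convex.

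\section{Lower Complexity Bounds}\label{sec:low}

In this section, we turn a martingale of large variation into two convex sets whose intersection is hard to find. We first spread the variation evenly over time.

\begin{lemma}\label{lem:flat}
Let $(x_t,y_t)_{t=0}^k$ be a martingale with variation $\gamma$, $\|x_k\|_{L_r}\le1$ and $\|y_k\|_{L_{r'}}\le1$. For every even $h\ge2$, there is a martingale $(x_t',y_t')_{t=0}^h$ with the following properties. It obeys the same norm bounds, and its components take values among those of the original, up to sign. Moreover, $\E\ip{x_t'}{y_t'}$ depends only on the parity of $t$, and its two values satisfy
\[
c_{\rm odd}-c_{\rm even}=\frac{\gamma}{h+2k+2}.
\]
\end{lemma}

\begin{proof}
Insert idle steps so that the martingale has $2k$ steps, with $c_t$ increasing only at odd times and decreasing only at even times. Then $\sum_t(-1)^{t+1}(c_t-c_{t-1})=\gamma$. Extend the martingale to all integer times by keeping it constant outside $[0,2k]$.

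At time $0$, reveal an independent fair coin and an independent $\tau$, uniform on the even integers in $[-h,2k]$. According to the coin, let $(x_t',y_t')$ be $(x_{t+\tau},y_{t+\tau})$ or $(x_{t+\tau-1},-y_{t+\tau-1})$. This is a martingale, and Jensen's inequality preserves the norm bounds. For $0\le t\le h$,
\[
\E\ip{x_t'}{y_t'}=\frac12\E_\tau[c_{t+\tau}-c_{t+\tau-1}]=\frac1{h+2k+2}\sum_{\substack{1\le s\le2k\\ s\equiv t\ (\mathrm{mod}\ 2)}}(c_s-c_{s-1}).\qedhere
\]
\end{proof}

Next, consider a complete $w$-ary tree of depth $h$. Each internal vertex $v$ has an independent uniform pointer $P(v)$ to one of its children. Alice knows the pointers at even depths, and Bob knows those at odd depths. Let $v_0,\dots,v_h$ be the path from the root that follows the pointers.

\begin{lemma}\label{lem:ptr}
Suppose that Alice and Bob run a deterministic protocol in phases. In each phase, they simultaneously send messages of fixed lengths, with at most $I$ bits sent overall. Let $C_s$ consist of $v_s$ and the messages of the first $s$ phases. Given $C_s$, their inputs are independent. For $s<h$, the expected total variation distance $\epsilon_s$ between the law of $P(v_s)$ given $C_s$ and the uniform law satisfies
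\[
\epsilon_s\le s\sqrt{(I+h\log_2w)/w}.
\]
\end{lemma}

\begin{proof}
Each value of $C_s$ specifies a product set of inputs, which gives the independence. Clearly, $\epsilon_0=0$.

Suppose that $v_s$ belongs to Alice; the other case is symmetric. Let $Z$ be Bob's message in phase $s+1$. For a child $u$ of $v_s$, let $\tau_u$ be the distance from uniform of the law of $P(u)$ given $(C_s,Z)$.

Given $C_s$, both $v_{s+1}$ and Alice's next message are functions of her input. Conditioning on them does not change the law of Bob's input, so $\epsilon_{s+1}=\E\tau_{v_{s+1}}$. Likewise, conditioning on $Z$ does not change the law of $P(v_s)$. Hence,
\[
\epsilon_{s+1}\le\epsilon_s+\E\frac1w\sum_u\tau_u.
\]
Relative entropy with respect to a product measure is superadditive. Thus, Pinsker's inequality bounds $\E\sum_u\tau_u^2$ by the mutual information between Bob's input and $(C_s,Z)$. This is at most $I+h\log_2w$. The Cauchy--Schwarz inequality completes the induction.
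\end{proof}

\begin{theorem}\label{thm:low}
Let $(x_t,y_t)_{t=0}^k$ be a martingale in $X\times X^*$ with variation $\gamma>0$, $\|x_k\|_{L_r}\le1$ and $\|y_k\|_{L_{r'}}\le1$. Put $j=\lceil T/D\rceil$ and $\delta_0=\gamma/(j+2k+4)$, and let $0<\eta\le1/8$. Then
\[
\Err_T(\ell_r^N(X),B)\ge(1-7\eta)\frac{\delta_0}2\qquad\text{whenever}\qquad N\ge\frac{Kj}{(\eta\delta_0)^2}\log\frac{mTB}{\eta\delta_0}.
\]
The constant $K$ depends only on $r$ and on the largest norms of the values of the martingale. If all values lie in the unit balls, then $K$ is absolute and $r\in\{1,\infty\}$ is also allowed.
\end{theorem}

\begin{proof}
Let $h\in\{j+1,j+2\}$ be even. Apply Lemma~\ref{lem:flat}, and put $\delta=c_{\rm odd}-c_{\rm even}\in[\delta_0,1]$. Let $I=2mTB$. Choose an integer $w$ that is a large constant multiple of $(mTB/(\eta\delta))^4$, up to rounding. Since $h\le3T$, we then have
\begin{equation}\label{eq:w}
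1/w\le\eta,\qquad h\sqrt{(I+h\log_2w)/w}\le\eta\delta.
\end{equation}

\emph{Vectors on the leaves.} Represent $(x_t',y_t')$ as a function of independent uniform seeds $\zeta_0,\dots,\zeta_t$, so that it is a martingale in their filtration. Give every vertex of the $w$-ary tree $N$ independent seeds. For a leaf $v$, define $x^v\in X^N$ and $y^v\in(X^*)^N$ as follows: their $l$-th coordinates are $x_h'$ and $y_h'$, evaluated on the $l$-th seeds along the path to $v$.

Let $s(u,v)$ be the depth of the last common ancestor of leaves $u$ and $v$. Given the seeds down to that ancestor, the two continuations are independent martingales. Thus, $\ip{x^u}{y^v}$ is an average of $N$ independent bounded terms with mean $c_{\rm odd}$ or $c_{\rm even}$, according to the parity of $s(u,v)$.

Apply Hoeffding's inequality to these $w^{2h}$ averages and to $\|x^v\|^r$ and $\|y^v\|_*^{r'}$. For $N$ as in the statement, some choice of seeds puts every inner product within $\eta\delta$ of its mean and makes every norm at most $1+\eta$. The norm bound is automatic when all values lie in the unit balls.

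Fix these seeds and divide all vectors by $1+\eta$. All norms are now at most $1$, and
\begin{equation}\label{eq:ip}
|\ip{x^u}{y^v}-\bar c_{s(u,v)}|\le\eta\delta,
\end{equation}
where $\bar c_s$ depends only on the parity of $s$ and $(1-2\eta)\delta\le\bar c_{\rm odd}-\bar c_{\rm even}\le\delta$.

\emph{The functions.} Choose network nodes $a$ and $b$ at distance $D$, with $b\ne1$. Let $K_a$ be the convex hull of the points $x^u$ whose leaves $u$ are consistent with all of Alice's pointers. Define $K_b$ in the same way from Bob's pointers. Set
\[
f_a=\tfrac12\dist(\cdot,K_a),\qquad f_b=\tfrac12\dist(\cdot,K_b),\qquad f_i=0\ \text{ otherwise}.
\]
Then $M=1$, and $F^\star=0$ because $x^{v_h}\in K_a\cap K_b$.

Let $\bar y$ be the average of $y^v$ over the children $v$ of $v_{h-1}$. A leaf consistent with Alice can leave the pointer path only at an odd depth. If it is not a child of $v_{h-1}$, then $s(u,v)$ is odd for all these children $v$. If it is a child, then $s(u,v)=h-1$ for all but one of them. Hence, \eqref{eq:ip} gives
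\[
\ip{\cdot}{\bar y}\ge\bar c_{\rm odd}-\delta/w-\eta\delta\qquad\text{on }K_a.
\]
For a leaf $u$ consistent with Bob, $s(u,v_h)$ is even, including when $u=v_h$. Hence,
\[
\ip{\cdot}{y^{v_h}}\le\bar c_{\rm even}+\eta\delta\qquad\text{on }K_b.
\]
Both functionals have norm at most $1$, so they bound the two distances from below. For every $x$, we obtain
\begin{equation}\label{eq:sep}
2F(x)\ge(1-5\eta)\delta+\ip{x}{y^{v_h}-\bar y}.
\end{equation}

\emph{The protocol.} Draw the pointers at random. By averaging over the shared coins, it suffices to consider a deterministic protocol. Divide the rounds into $j$ phases of at most $D$ rounds each.

A message sent by $b$ in round $t$ cannot affect a message sent by $a$ before round $t+D$, and conversely. All other nodes have known functions. Therefore, the messages sent by $a$ and $b$ form a protocol as in Lemma~\ref{lem:ptr}, with $j\le h-1$ phases and at most $I$ bits.

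Since $b\ne1$, the output $\hat x$ is determined by these messages and Alice's input. The last pointer $P(v_{h-1})$ belongs to Bob, so it is independent of $\hat x$ given $C_{h-1}$. If it were conditionally uniform, the last term in~\eqref{eq:sep} would have mean zero at $x=\hat x$. Since $|\ip{\hat x}{y^v}|\le1$, Lemma~\ref{lem:ptr} and~\eqref{eq:w} show that its mean is at least $-2\eta\delta$. Thus, $2\E F(\hat x)\ge(1-7\eta)\delta$.
\end{proof}

We can now prove the two main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With $B=N^2$, the condition in Theorem~\ref{thm:low} holds for every fixed $\eta$ once $N$ is large. By~\eqref{eq:var}, for all $k\ge1$,
\[
\Err_T^\infty\ge\frac{\beta_{r,k}(E)}{2(j+2k+4)}.
\]
Taking $k=j$ proves the lower bound in (i). Letting $T\to\infty$ and then $k\to\infty$ proves the lower bound in (ii).

For the upper bounds, apply Theorem~\ref{thm:lip} to $\ell_r^N(X)$, whose constants $\beta_{r,k}$ are at most those of $E$. For fixed $X$, $m$, $T$ and $\eta$, a message of $N^2$ bits can hold $m$ messages of that protocol once $N$ is large. We may therefore let $\eta\to0$.

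For (i), if $j\le3$, the output $0$ has error at most $1$. Otherwise, run the protocol on a virtual star centered at node $1$, relaying each of its rounds in $D$ network rounds. This allows $T'=2\lfloor T/(2D)\rfloor\in[j/4,j]$ virtual rounds. The error is at most $\beta_{r,T'}(E)/T'\le4\beta_{r,j}(E)/j$.

For (ii), a breadth-first tree rooted at node $1$ has $\sum_iM_id_i\le D$. Now suppose that $\mathcal G$ is a tree. Some vertex or edge midpoint is within distance $D/2$ of every node. The weighted sum of distances is affine along an edge, so some root satisfies $\sum_iM_id_i\le D/2$. Forwarding a rounded output from this root to node $1$ takes at most $D$ more rounds, which does not affect the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The upper bound follows from~\eqref{eq:Lam} and Theorem~\ref{thm:lip} with $r=2$ and $\eta=1/T$, or from the output $0$ when $j\le2$.

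For the lower bound, let $k=\min\{\lfloor p^*\rfloor,\lfloor\frac12\log_2n\rfloor,j\}$. Index the coordinates of $\R^{2^k}$ by strings in $\{0,1\}^k$, and reveal a uniform string one bit at a time. Let $x_t$ be the uniform probability vector on the strings that agree with its first $t$ bits. Define $y_t$ to be $(-1)^{t+1}/3$ on these strings, and $(-1)^s$ on a string that first disagrees at position $s\le t$.

The sequence $x_t$ is a martingale. So is $y_t$, because
\[
\tfrac12(-1)^{t+1}+\tfrac12\cdot\tfrac13(-1)^{t+2}=\tfrac13(-1)^{t+1}.
\]
Since $\ip{x_t}{y_t}=(-1)^{t+1}/3$, the pair $(x_t,y_t/2)$ has variation $k/3$. For $p\le2$, we have $\|x_t\|_p\le1$ and $\|y_t/2\|_{p'}\le2^{k/p'}/2\le1$. For $p>2$, exchange the two components.

Apply Theorem~\ref{thm:low} with $X=\ell_p^{2^k}$, $r=p$, $\eta=1/14$ and $N=\lfloor\sqrt n\rfloor$. Here $\delta_0\ge k/(21j)$, so the assumption on $n$ gives the required bound on $N$. The error is $\Omega(k/j)$.

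The space $\ell_p^N(X)$ is isometric to a coordinate subspace of $\ell_p^n$. Composing the hard functions with the coordinate projection transfers the bound to $\ell_p^n$. Composing further with the projection onto the diagonal, which is contractive, transfers it to $S_p^n$.
\end{proof}

\section{Discussion}\label{sec:disc}

Table~\ref{tab:two} collects the upper bounds. Their dependence on the accuracy and the function parameters is the one found for the Euclidean norm in~\cite{ULGN}, without extra logarithmic factors. The geometry enters through the single factor $\beta$.

\begin{table}[h]
\centering
\caption{Communication rounds in a norm with $\beta=\beta_2(X)$. The first row is tight in the sense of Theorem~\ref{thm:main}.}\label{tab:two}
\begin{tabular}{ll}\toprule
Function class & Rounds\\\midrule
Lipschitz & $O(\beta DMR/\varepsilon)$\\
Lipschitz and strongly convex & $O(\beta DM/\sqrt{\mu\varepsilon})$\\
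Smooth & $O(\beta D\sqrt{LR^2/\varepsilon})$\\
Smooth and strongly convex & $O(\beta D\sqrt{L/\mu}\,\log(\Delta_0/\varepsilon))$\\\bottomrule
\end{tabular}
\end{table}

Communication and oracle complexity depend on different properties of the norm. In $\ell_p$ with $p>2$, the oracle exponents are $p$ for Lipschitz functions and $p/(p+2)$ for smooth functions~\cite{NY,GN}. The communication exponents remain $1$ and $1/2$. Thus, for $p>2$, even smooth problems need polynomially fewer rounds than the number of iterations of any centralized gradient method. On the other hand, there are superreflexive spaces that are not UMD~\cite{Pi}. By Theorem~\ref{thm:main}, uniform convexity and uniform smoothness together do not guarantee the rate $1/T$.

The appearance of martingales has a short explanation, which the proofs do not use. Put a prior on $(f_1,f_2)$, and let two agents take turns announcing their conditional expectation of the minimizer $x^\star$, as in agreement protocols~\cite{Aa}. The announcements form a martingale. By Jensen's inequality, the average $\bar x_i$ of the announcements of agent $i$ satisfies $\E f_i(\bar x_i)\le\E f_i(x^\star)$. The difference $\bar x_1-\bar x_2$ is $2/T$ times the sum of every second increment of the martingale. Bounding this sum is exactly what the UMD inequality does.

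The results count communication only. Line 3 of Algorithm~\ref{alg} is a local convex problem in $f_i$ and $f_i^*$, and we do not bound the work needed to solve it. The kernel of Lemma~\ref{lem:explicit} is separable, but the general kernel of Lemma~\ref{lem:kernel} may be expensive to evaluate. The algorithm also needs a spanning tree and the constants in Assumption~\ref{as}.

\section{Conclusions}\label{sec:conc}

We have shown that the high-dimensional communication complexity of Lipschitz convex optimization is determined by the UMD constant of the norm. The bounds are tight up to constants for every graph and every number of rounds, and asymptotically exact on trees.

Three questions remain. The factor $\beta$ is proved necessary only for the Lipschitz class, and a smaller constant may suffice in the other three. The lower bound for a general space uses its $\ell_r$-sums, and we do not know whether the subspaces of an infinite-dimensional space always suffice. Finally, it is open whether one method can be optimal in both communication and local oracle calls in every norm.

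\begin{thebibliography}{99}\small
\bibitem{Aa} S. Aaronson, The complexity of agreement, STOC, 2005.
\bibitem{AS} Y. Arjevani and O. Shamir, Communication complexity of distributed convex learning and optimization, NeurIPS, 2015.
\bibitem{BGMM} B. Bullins, C. Guzm\'an, D. Mart\'inez-Rubio and M. Molina, The first-order oracle complexity of Lipschitz convex optimization in nondual settings, arXiv:2609.20687, 2026.
\bibitem{Bu} D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, Ann. Probab. 12 (1984).
\bibitem{DN} D. Dvinskikh, A. Novitskii, D. Yarmoshik, A. Rogozin, V. Matyukhin and A. Gasnikov, Accelerated consensus and decentralized optimization over slowly varying networks, arXiv:2609.33824, 2026.
\bibitem{DT} D. Dvinskikh and D. Tiapkin, Improved complexity bounds in Wasserstein barycenter problem, AISTATS, 2021.
\bibitem{FRS} D. J. Foster, A. Rakhlin and K. Sridharan, ZigZag: a new approach to adaptive online learning, COLT, 2017.
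\bibitem{GN} C. Guzm\'an and A. Nemirovski, On lower complexity bounds for large-scale smooth convex optimization, J. Complexity 31 (2015).
\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces}, Vol. I, Springer, 2016.
\bibitem{JT} A. Jambulapati and K. Tian, Revisiting area convexity: faster box-simplex games and spectrahedral generalizations, NeurIPS, 2023.
\bibitem{KKV} N. Kalton, S. V. Konyagin and L. Vesel\'y, Delta-semidefinite and delta-convex quadratic forms in Banach spaces, Positivity 12 (2008).
\bibitem{LLZ} G. Lan, S. Lee and Y. Zhou, Communication-efficient algorithms for decentralized and stochastic optimization, Math. Program. 180 (2020).
\bibitem{LM} P.-L. Lions and B. Mercier, Splitting algorithms for the sum of two nonlinear operators, SIAM J. Numer. Anal. 16 (1979).
\bibitem{NT} F. Nazarov and S. Treil, The hunt for a Bellman function, St. Petersburg Math. J. 8 (1997).
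\bibitem{NY} A. Nemirovski and D. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{NW} N. Nisan and A. Wigderson, Rounds in communication complexity revisited, SIAM J. Comput. 22 (1993).
\bibitem{Pi} G. Pisier, Un exemple concernant la super-r\'eflexivit\'e, S\'eminaire Maurey--Schwartz, 1974--1975.
\bibitem{Ra} N. Randrianantoanina, Non-commutative martingale transforms, J. Funct. Anal. 194 (2002).
\bibitem{Rog} A. Rogozin, A. Beznosikov, D. Dvinskikh, D. Kovalev, P. Dvurechensky and A. Gasnikov, Decentralized distributed optimization for saddle point problems, arXiv:2102.07758, 2021.
\bibitem{S17} K. Scaman, F. Bach, S. Bubeck, Y. T. Lee and L. Massouli\'e, Optimal algorithms for smooth and strongly convex distributed optimization in networks, ICML, 2017.
\bibitem{S18} K. Scaman, F. Bach, S. Bubeck, Y. T. Lee and L. Massouli\'e, Optimal algorithms for non-smooth distributed optimization in networks, NeurIPS, 2018.
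\bibitem{Sh} J. Sherman, Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow, STOC, 2017.
\bibitem{SST} N. Srebro, K. Sridharan and A. Tewari, On the universality of online mirror descent, NeurIPS, 2011.
\bibitem{TL} J. N. Tsitsiklis and Z.-Q. Luo, Communication complexity of convex optimization, J. Complexity 3 (1987).
\bibitem{ULGN} C. A. Uribe, S. Lee, A. Gasnikov and A. Nedi\'c, A dual approach for optimal algorithms in distributed optimization over networks, arXiv:1809.00710, 2018.
\bibitem{YK} D. Yarmoshik and M. Klimenko, A communication complexity lower bound for nonuniformly convex consensus optimization, arXiv:2606.12675, 2026.
\end{thebibliography}

\end{document}
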